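\documentclass[12pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\fppf}{\mathrm{fppf}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Spec}{Spec}

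\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{On generic monodromy and $p$-torsion of Brauer groups in families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\CV$ be a geometrically semisimple $\ell$-adic local system on a smooth variety of any dimension over $\FF_p$. We show that all the subvarieties on which the monodromy of $\CV$ drops are solutions of a single algebraic differential equation of first order. For a smooth projective family, the fibers which do not solve this equation have the generic Picard number and no new Tate classes. We also show that, away from such an equation, the $p$-primary Brauer groups of the fibers over separably closed fields are uniformly bounded modulo their divisible parts. If the transcendental cohomology is absolutely irreducible with infinite geometric monodromy, one power of $p$ kills all of them. This is a uniform version, over bases of any dimension, of the finiteness of the exponent studied by D'Addezio and by Li--Qin.
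\end{abstract}

\section{Introduction}
Let $X$ be a smooth projective geometrically integral variety over a finitely generated field $k$ of characteristic $p>0$, and write $\Br(X)=H^2_{\et}(X,\GG_m)$. Extending work of D'Addezio on abelian varieties, Li and Qin \cite[Thm.~1.2]{LQ} proved that $\Br(X_{k^s})^{G_k}[p^\infty]$ has finite exponent exactly when $X$ satisfies the Tate conjecture for divisors:
\begin{conj}[$T^1(X)$]\label{tate}
For a prime $\ell\neq p$, the space $H^2(X_{k^s},\QQ_\ell(1))^{G_k}$ is spanned by the classes of divisors on $X$.
\end{conj}
Two questions arise when $X$ moves in a family. Which fibers acquire new Tate classes? Is the exponent bounded independently of the fiber? Removing a closed subset from the base does not help: for products of two elliptic curves, new Tate classes appear along all modular curves and all graphs of powers of Frobenius. We show that it is enough to remove the solutions of a differential equation.

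Throughout, $B$ is a smooth connected variety of positive dimension over $\FF_p$, with function field $K$.
\begin{defn}
A \emph{web} on $B$ is a dense open subset $U\subseteq B$ together with a nonzero section $\omega\in H^0(U,\Sym^m\Omega^1_U)$, for some $m\geq1$. Let $k$ be any field of characteristic $p$. A point $b\in B(k)$ is \emph{transverse} to the web if $b\in U(k)$ and $b^*\omega\neq0$ in $\Sym^m\Omega^1_{k/\FF_p}$.
\end{defn}
For $B=\mathbb{A}^r$ and $k=\FF_p(t)$ this is a condition $P(b,db/dt)\neq0$, where $P$ is a nonzero polynomial. Families over an infinite finitely generated field are included by spreading out.

\begin{thm}\label{mainthm}
Let $\ell\neq p$ and let $\CV$ be a geometrically semisimple lisse $\QQ_\ell$-sheaf on $B$, for instance $\bigoplus_iR^if_*\QQ_\ell$ for a smooth proper morphism $f$. Let $\Pi$ be the image of $\pi_1(B)$ in the corresponding representation. There is a web on $B$ such that, for every finitely generated field $k$ and every transverse point $b\in B(k)$, the image of $G_k$ is open in $\Pi$.
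\end{thm}

Serre's Frattini argument \cite[\S\,10.6]{Ser} shows that, over a fixed infinite finitely generated field, the rational points with non-open image form a thin set. For curves in characteristic $0$ they are finite in number by Cadoret--Tamagawa \cite{CT}; in characteristic $p$ this finiteness needs a further hypothesis (see the introduction of \cite{Amb}). Theorem \ref{mainthm} gives an algebraic constraint, in every dimension and for all fields at once. It is special to characteristic $p$: over $\mathbb{C}$ the tangent directions of the modular curves are Zariski dense in the projectivized tangent bundle of the $(j,j')$-plane.

When the geometric monodromy is infinite, no closed point of $B$ has open image. The theorem says that a general tangent vector makes up for this.
\begin{cor}\label{tangent}
There is a dense open subset $W$ of the tangent bundle of $B$ with the following property. If $S\to B$ is a morphism from a smooth connected variety over $\FF_p$ and a single tangent vector of $S$ maps into $W$, then the image of $\pi_1(S)$ is open in $\Pi$.
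\end{cor}

In the remaining statements $f:\CX\to B$ is smooth projective with geometrically connected fibers, $X/K$ is its generic fiber, and $X_b/k$ is its fiber at $b\in B(k)$.
\begin{cor}\label{NS}
There is a web on $B$ such that $\NS(X_{\bar K})_\QQ\cong\NS(X_{b,\bar k})_\QQ$ for every field $k$ and every transverse $b\in B(k)$. If $X$ satisfies Conjecture \ref{tate} over all finite extensions of $K$ and $k$ is finitely generated, then $T^1(X_b)$ holds and $\Br(X_{b,k^s})^{G_k}$ has finite exponent.
\end{cor}
The locus where the Picard number jumps was shown to be sparse by Ambrosi \cite{Amb}. Its nowhere density in non-archimedean topologies was studied by Maulik--Poonen \cite{MP} and Christensen \cite{Chr}.

Our second theorem bounds the $p$-primary Brauer group before Galois invariants are taken.
\begin{thm}\label{brauerthm}
Put $\delta=\dim_{\QQ_p}V_p\Br(X_{K^s})$.
\begin{enumerate}
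\item There are a web on $B$ and a power $N$ of $p$ such that, for every field $k$ and every transverse $b\in B(k)$, the group $N\cdot\Br(X_{b,k^s})[p^\infty]$ is isomorphic to a subgroup of $(\QQ_p/\ZZ_p)^\delta$.
\item Assume that for some $\ell\neq p$ the representation
$$T=H^2(X_{\bar K},\QQ_\ell(1))/\NS(X_{\bar K})\otimes\QQ_\ell$$
of $\pi_1(B)$ is absolutely irreducible and has infinite geometric monodromy. Then $\delta=0$. Hence $N$ kills $\Br(X_{b,k^s})[p^\infty]$ for every field $k$ and every transverse $b\in B(k)$.
\end{enumerate}
\end{thm}
Part (1) is the precise sense of the bound modulo divisible groups mentioned in the abstract. For $\ell$ different from the characteristic, uniform bounds for $\ell$-primary Brauer groups in one-parameter families are due to Cadoret--Charles \cite{CC} and Ambrosi \cite{Amb}. The $p$-primary Brauer group of an individual K3 surface was bounded by Lazda--Skorobogatov \cite{LS} and in \cite{LQ}. The vanishing of $\delta$ is modeled on the finiteness theorems for $A(K^s)[p^\infty]$ proved for certain abelian varieties $A$ by Voloch \cite{Vol} and D'Addezio \cite[Thm.~1.1.3]{DA1}.

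\begin{cor}\label{surfaces}
Fix $p$ and $d\geq4$. There are a web on the space of smooth forms of degree $d$ in four variables and a power $N$ of $p$ with the following property. Every surface $Y\subset\PP^3_k$ defined by a transverse form has geometric Picard number $1$, and $N$ kills $\Br(Y_{k^s})[p^\infty]$. If $k$ is finitely generated, $T^1(Y)$ holds. For all large $h$, this applies to the form over $\FF_p(t)$ with coefficients
$$a_i=t^{ph^{2i}}+t^{1+ph^{2i+1}},\qquad 1\leq i\leq\tbinom{d+3}{3}.$$
\end{cor}

\begin{rem}
Transversality cannot be omitted from Theorem \ref{brauerthm}. Composing the generic point with the powers of Frobenius, we obtain as fibers the base changes of $X$ to the fields $(K^s)^{1/p^n}$, whose union is $\bar K$. No single $N$ works for these fibers once $\dim V_p\Br(X_{\bar K})>\delta$, as happens for quartic surfaces.

We do not prove Conjecture \ref{tate} itself. We do not bound the index in Theorem \ref{mainthm}, and so we obtain no uniform bound for the prime-to-$p$ Brauer groups. The web and the integer $N$ are not made explicit.
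\end{rem}

\subsection*{Outline of Proofs}
We replace the \'etale covers in Serre's argument by inseparable ones. A point over a separably closed field which lifts to an inseparable cover satisfies a first-order equation (Proposition \ref{finite}); this principle is familiar from the Mordell--Lang problem in characteristic $p$ (cf.\ \cite{BV}). Applied to a $p$-divisible group, it shows that a transverse point acquires no new separable $p$-divisible torsion. By induction along the slope filtration, the same then holds for the horizontal Frobenius-invariant sections of any $F$-isocrystal.

If the monodromy drops at $b$, some irreducible overconvergent $F$-isocrystal acquires a constant direct summand at $b$. For transverse $b$ this gives a subobject and a quotient of the same slope over an open subset of $B$. D'Addezio's minimal slope theorem then forces the $F$-isocrystal to be isoclinic. This holds at every place above $p$, so the geometric monodromy of that constituent is finite, which is a contradiction. For Theorem \ref{brauerthm} we apply Proposition \ref{finite} to a finite subscheme of $R^2f_*\mu_{p^n}$.

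\subsection*{Notations}
\subsubsection*{Fields and groups}
We write $k^s\subseteq\bar k$ for a separable and an algebraic closure of $k$, and $G_k=\Gal(k^s/k)$. For an abelian group $A$ we put $T_pA=\varprojlim A[p^n]$ and $V_pA=T_pA[1/p]$. The \emph{geometric monodromy} of a representation of $\pi_1(B)$ or of $G_k$ is the image of the kernel of the map to $G_{\FF_p}$.
\subsubsection*{Webs}
The symmetric algebra of a vector space is a domain. So finitely many webs have a product, and a point is transverse to the product if and only if it is transverse to each factor. We multiply webs and shrink their open sets without further comment. Transversality is preserved by separable algebraic extensions of $k$, and the generic point of $B$ is transverse to every web.
\subsubsection*{$F$-isocrystals}
Unless coefficients are mentioned, $F$-isocrystals are $\QQ_p$-linear and relative to the absolute Frobenius; see \cite{Ke1} for the basic theory. If the slopes are constant there is a slope filtration, whose first step has the smallest slope. For $\lambda\in\QQ$, let $D_\lambda$ be the standard $F$-isocrystal of slope $\lambda$ over $\FF_p$, or any pullback of it. Let $L$ be a field with a finite $p$-basis and let $b\in B(L)$. For an $F$-isocrystal $M$ defined near $b$ we put
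$$H(b^*M)=\Hom(D_0,b^*M).$$
This is the space of horizontal Frobenius-invariant vectors over a Cohen ring of $L$. It is left exact in $M$, and its dimension is at most the multiplicity of the slope $0$ in $b^*M$.

\section{Preliminaries}
Both theorems rest on the following statement about finite morphisms.
\begin{prop}\label{finite}
Let $Z$ be a scheme finite over a dense open subset of $B$. There are a web $(U,\omega)$, a connected finite \'etale cover $U'\to U$ and $B$-morphisms $s_1,\dots,s_r:U'\to Z$ with the following property. Let $L$ be a separably closed field, let $b\in B(L)$ be transverse, and let $b'\in U'(L)$ lift $b$. Then the points $s_i(b')$ are distinct, and they are all the $L$-points of $Z$ above $b$. In particular $|Z_b(L)|=|Z_K(K^s)|$.
\end{prop}
\begin{proof}
We may assume that $Z$ is reduced. Over a small enough $U$, it is a disjoint union of integral schemes dominating $U$, and those whose function field is separable over $K$ are \'etale over $U$. Let $U'$ be a connected finite \'etale cover splitting the \'etale components, and let the $s_i$ be the resulting sections. It remains to find, for each other component $Z_0$, a web such that no transverse point lifts to $Z_0$.

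Choose an element $z$ of the function field of $Z_0$ which is inseparable over $K$. Its minimal polynomial has the form $Q(T^p)$, where
$$Q(Y)=Y^m+\sum_{j<m}c_jY^j\in K[Y]$$
is irreducible. Some $c_j$ is not in $K^p$, since otherwise $Q(T^p)$ would be a $p$-th power. Therefore
$$\theta=\sum_{j<m}dc_j\otimes Y^j$$
is a nonzero element of the ring $\Sym^\bullet\Omega^1_K\otimes_KK[Y]/(Q)$. This ring is a domain, and it is free of rank $m$ over $\Sym^\bullet\Omega^1_K$. So the norm $\omega_0\in\Sym^m\Omega^1_K$ of $\theta$ is nonzero.

Shrink $U$ so that the $c_j$ are regular on $U$ and $z$ is regular on $Z_0$. Suppose that $b\in U(L)$ lifts to $Z_0(L)$, and let $\zeta\in L$ be the value of $z$ at the lift. Then $\zeta^p$ is a root of $b^*Q$. Differentiating this relation gives
$$\sum_{j<m}\zeta^{pj}\,b^*(dc_j)=0\quad\text{in }\Omega^1_L.$$
Thus the polynomials $b^*Q$ and $b^*\theta$ have the common root $\zeta^p$. Their resultant is $b^*\omega_0$, which therefore vanishes.
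\end{proof}

\begin{lem}\label{pdiv}
Let $\CG$ be a $p$-divisible group over a dense open subset of $B$. There is a web such that
$$\dim V_p\CG_b(L)\leq\dim V_p\CG(K^s)$$
for every separably closed field $L$ and every transverse $b\in B(L)$.
\end{lem}
\begin{proof}
Write $\CG(K^s)$ as the direct sum of $(\QQ_p/\ZZ_p)^d$ and a finite group killed by $p^e$. Apply Proposition \ref{finite} to $\CG[p^e]$ and $\CG[p^{e+1}]$. For transverse $b$ we get
$$\frac{|\CG_b(L)[p^{e+1}]|}{|\CG_b(L)[p^{e}]|}=\frac{|\CG(K^s)[p^{e+1}]|}{|\CG(K^s)[p^{e}]|}=p^d.$$
The left side is at least $p^{\dim V_p\CG_b(L)}$.
\end{proof}

\begin{lem}\label{tensor}
Let $V$ be a finite-dimensional vector space over an algebraically closed field of characteristic $0$, and let $G\subseteq\GL(V)$ be connected and semisimple. There is an integer $A$ such that every connected semisimple subgroup $H\subsetneq G$ satisfies $(V^{\otimes a})^H\neq(V^{\otimes a})^G$ for some $a\leq A$.
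\end{lem}
\begin{proof}
Up to conjugacy there are finitely many such subgroups \cite{Ric}, so we may fix $H$. The variety $G/H$ is affine of positive dimension, so $\CO(G)^H\neq\CO(G)^G$. As $G\subseteq\mathrm{SL}(V)$, the representation $\CO(G)$ is a quotient of a direct sum of tensor powers of $V$. The claim follows by complete reducibility.
\end{proof}

\section{Proofs of Theorem \ref{mainthm} and its corollaries}
Here we deduce Theorem \ref{mainthm} from Theorem \ref{keythm}, whose proof occupies the next section.

We use the following known results. Every irreducible lisse $\overline{\QQ}_\ell$-sheaf on $B$ has a twist by a character of $G_{\FF_p}$ whose determinant has finite order \cite[1.3.4]{De1}. Let $\CW$ be irreducible with determinant of finite order.
\begin{enumerate}
\item[(C1)] The characteristic polynomials of the Frobenius elements on $\CW$ have their coefficients in one number field $E$. Their roots have absolute value $1$ at every archimedean place and are units at every finite place not dividing $p$ \cite{Laf,De2}.
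\item[(C2)] For each embedding $\iota:E\to\overline{\QQ}_p$ there is an irreducible overconvergent $F$-isocrystal $\CW_\iota$ with coefficients in $\overline{\QQ}_p$ whose Frobenius polynomials are the images under $\iota$ of those of $\CW$. The Frobenius polynomials of an overconvergent $F$-isocrystal determine its semisimplification \cite{Abe,Ke2}.
\item[(C3)] On a smooth connected variety over $\FF_p$, pure lisse sheaves and pure overconvergent $F$-isocrystals are geometrically semisimple. If two pure objects have matching Frobenius polynomials and one of them has nonzero geometric invariants, then so does the other \cite{De1,DA2}.
\end{enumerate}
For an $F$-isocrystal, ``geometric'' refers to the underlying isocrystal. The next lemma is the usual argument with Kronecker's theorem (cf.\ \cite{Kos}).

\begin{lem}\label{kronecker}
If $\CW_\iota$ is generically isoclinic for every $\iota$, then $\CW$ has finite geometric monodromy.
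\end{lem}
\begin{proof}
The determinant has finite order, so the generic slope is $0$. By semicontinuity of the Newton polygon, all slopes at all closed points are $0$. By (C1) and Kronecker's theorem, the Frobenius eigenvalues are roots of unity. Their degrees over $\QQ$ are bounded, so their orders divide a fixed integer $e$. By the Chebotarev density theorem, $g^e$ is unipotent for every $g$ in the Zariski closure of the image of $\pi_1(B)$. The identity component of the Zariski closure of the geometric monodromy is semisimple \cite[1.3.9]{De1}, and it contains no nontrivial torus. Hence it is trivial.
\end{proof}

\subsubsection*{Proof of Theorem \ref{mainthm}}
\begin{proof}
Let $V$ be a stalk of $\CV\otimes\overline{\QQ}_\ell$, and let $G\subseteq\GL(V)$ be the identity component of the Zariski closure of the geometric monodromy. It is semisimple by \cite[1.3.9]{De1}. Take $A$ as in Lemma \ref{tensor}. Let $\Sigma$ be the finite set of irreducible constituents of the sheaves $\CV^{\otimes a}\otimes\overline{\QQ}_\ell$ with $1\leq a\leq A$, each twisted so that its determinant has finite order. Twisting does not change the geometric monodromy.

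For $\CW\in\Sigma$ and each of the finitely many $\iota$, choose an irreducible $\QQ_p$-linear overconvergent $F$-isocrystal $P_{\CW,\iota}$ such that $\CW_\iota$ is a direct summand of $P_{\CW,\iota}\otimes\overline{\QQ}_p$. The other irreducible summands are conjugates of $\CW_\iota$ over $\QQ_p$, so $P_{\CW,\iota}$ is pure. Our web is the product of the webs which Theorem \ref{keythm} attaches to the $P_{\CW,\iota}$ and to their duals.

Let $k$ be finitely generated and let $b\in B(k)$ be transverse. Spread $b$ out to a morphism $S\to B$, where $S$ is smooth and connected with function field $k$. Let $G_b$ be the Zariski closure of the geometric monodromy of $b^*\CV$. After a finite separable extension of $k$ we may assume that $G_b$ is connected, so that $G_b\subseteq G$. Geometrically, $b^*\CV$ is a direct sum of pure sheaves. Hence $G_b$ is semisimple by (C3) and \cite[1.3.9]{De1}.

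We claim that if $\CW\in\Sigma$ has a nonzero $G_b$-invariant vector, then $G$ acts trivially on $\CW$. Fix $\iota$ and put $P=P_{\CW,\iota}$. By (C3), the isocrystal underlying $b^*P$ is semisimple and has a nonzero trivial isotypic part. This part and the sum of the other isotypic parts are stable under Frobenius. So $b^*P$ has a nonzero direct summand which is pulled back from the field of constants of $S$. Since $k^s$ contains $\overline{\FF}_p$, the Dieudonn\'e--Manin classification gives a number $\lambda$ such that, over $k^s$,
$$\Hom(D_\lambda,b^*P)\neq0\quad\text{and}\quad\Hom(D_{-\lambda},b^*P^\vee)\neq0.$$
By Theorem \ref{keythm}, $\lambda$ is both the smallest and the largest generic slope of $P$. Thus $\CW_\iota$ is generically isoclinic. As $\iota$ was arbitrary, the claim follows from Lemma \ref{kronecker}.

For $a\leq A$, the representation $V^{\otimes a}$ of $G$ is a direct sum of members of $\Sigma$. The claim gives $(V^{\otimes a})^{G_b}=(V^{\otimes a})^G$. Hence $G_b=G$ by Lemma \ref{tensor}.

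The Lie algebra of a compact Zariski dense subgroup of the $\QQ_\ell$-points of a connected semisimple group is the whole Lie algebra of that group. Indeed it is an ideal, and the subgroup has finite and dense image in the corresponding quotient. So the geometric monodromy of $b^*\CV$ is open in that of $\CV$. Finally, $G_k$ has open image in $G_{\FF_p}$ because $k$ is finitely generated. Therefore $G_k$ has open image in $\Pi$.
\end{proof}

\subsubsection*{Proof of Corollary \ref{tangent}}
\begin{proof}
Regard $\omega$ as a function on the tangent bundle of $U$, and let $W$ be its non-vanishing locus. If a tangent vector of $S$ maps into $W$, the pullback of $\omega$ is a nonzero section of a vector bundle on a dense open subset of $S$. So the generic point of $S$ is transverse.
\end{proof}

\subsubsection*{Proof of Corollary \ref{NS}}
\begin{proof}
Apply Theorem \ref{mainthm} to $R^2f_*\QQ_\ell(1)$. If $b$ is transverse, then so is the point of the scheme $B$ below it, whose residue field is finitely generated. Ambrosi \cite[Thm.~1.4.2.2]{Amb} proved that in a smooth projective family the geometric N\'eron--Severi group tensored with $\QQ$ does not jump at a point with open image on $H^2$. This gives the first claim.

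Now let $k$ be finitely generated. The classes in $H^2$ with open stabilizer in $G_k$ are the classes with open stabilizer in $\Pi$. By assumption they lie in $\NS(X_{\bar K})\otimes\QQ_\ell$. Taking $G_k$-invariants gives $T^1(X_b)$, and the last claim is \cite[Cor.~1.3]{LQ}.
\end{proof}

\section{$F$-isocrystals over Separably Closed Fields}
In this section $L$ ranges over the separably closed fields with a finite $p$-basis. These include $k^s$ for every finitely generated $k$. We prove the following theorem.

\begin{thm}\label{keythm}
Let $P$ be an irreducible overconvergent $F$-isocrystal on $B$. There is a web with the following property. If $b\in B(L)$ is transverse and $\Hom(D_\lambda,b^*P)\neq0$, then $\lambda$ is the smallest generic slope of $P$.
\end{thm}

The main step does not involve overconvergence.

\begin{prop}\label{sections}
Let $M$ be a convergent $F$-isocrystal on a dense open subset of $B$. There are a web $(U,\omega)$ and a unit-root subobject $M^0\subseteq M|_U$ such that
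$$H(b^*M^0)=H(b^*M)$$
for every transverse $b\in B(L)$.
\end{prop}
\begin{proof}
We shrink the base so that the slopes are constant, and use induction on the rank. If $M$ has no negative slope, let $M^0$ be the slope $0$ step of the slope filtration. Otherwise let $M_1$ be the first step, of slope $-\nu<0$. The induction hypothesis for $M/M_1$ gives a web and a unit-root subobject $M_2\subseteq M/M_1$. For transverse $b$, every element of $H(b^*M)$ lies in the pullback of the preimage of $M_2$. So we may replace $M$ by this preimage and assume that there is an exact sequence
$$0\lra M_1\lra M\lra M_2\lra0$$
with $M_2$ unit-root.

Suppose first that $\nu>1$. By Drinfeld--Kedlaya \cite[Thm.~1.1.5]{DK}, consecutive generic slopes of an indecomposable convergent $F$-isocrystal differ by at most $1$. Hence every indecomposable summand of $M$ is isoclinic, and we take for $M^0$ the sum of those of slope $0$.

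Suppose now that $\nu\leq1$. The slopes of $M^\vee$ lie in $[0,1]$. By \cite[Lem.~5.8]{KP}, $M^\vee$ comes from a Dieudonn\'e crystal on a dense open subset $U$. The contravariant Dieudonn\'e functor $\mathbb{D}$ is an anti-equivalence over $U$ and over $L$ \cite{dJ}. So $M^\vee=\mathbb{D}(\CG)_\QQ$ for a $p$-divisible group $\CG$ over $U$, and
\begin{equation}\label{dieudonne}
H(b^*M)=\Hom\bigl(\mathbb{D}(\CG_b),\mathbb{D}(\QQ_p/\ZZ_p)\bigr)_\QQ=V_p\CG_b(L).
\end{equation}
Since the slopes are constant, $\CG$ has a maximal \'etale quotient $\CG^{\et}$ over $U$. The $G_K$-module $T_p\CG(K^s)$ embeds in $T_p\CG^{\et}(K^s)$, so it is unramified on $U$. It is therefore the Tate module of an \'etale $p$-divisible group $\CH$ over $U$. The natural map $\CH_K\to\CG_K$ extends over $U$, because each $\CH[p^n]$ is normal and each $\CG[p^n]$ is finite over $U$. We obtain a morphism
$$M^0:=\mathbb{D}(\CH)_\QQ^\vee\lra M.$$
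It is injective, since its composite with $M\to\mathbb{D}(\CG^{\et})^\vee_\QQ$ is injective. The group $\CH_b$ is constant over $L$, so
$$\dim H(b^*M^0)=\dim V_p\CG(K^s).$$
By \eqref{dieudonne} and Lemma \ref{pdiv}, this number is an upper bound for $\dim H(b^*M)$ when $b$ is transverse to a suitable web. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{keythm}]
Shrink the base so that $P$ has constant slopes. Only the finitely many slopes of $P$ can occur as $\lambda$. For each of them apply Proposition \ref{sections} to $M_\lambda=D_\lambda^\vee\otimes P$, and let $(U,\omega)$ be the product of the resulting webs.

If $b$ is transverse and $\Hom(D_\lambda,b^*P)\neq0$, then $M_\lambda^0\neq0$. The image of $D_\lambda\otimes M_\lambda^0\to P|_U$ is then a nonzero convergent subobject $P'$ which is isoclinic of slope $\lambda$. D'Addezio's theorem \cite[Thm.~1.2.2]{DA1} states that $P'$ has the same first step of the slope filtration as the smallest overconvergent subobject of $P|_U$ containing it. That subobject is $P|_U$, because irreducibility is preserved by restriction to a dense open subset \cite[Prop.~5.3.1]{Ke3}. So $\lambda$ is the smallest slope of $P$.
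\end{proof}

\section{Uniform Bounds for Brauer Groups}
We now prove Theorem \ref{brauerthm} and Corollary \ref{surfaces}. Let $g:Y\to\Spec L$ be a smooth projective geometrically integral variety over an arbitrary separably closed field of characteristic $p$. We use three facts from \cite[\S\,2]{LQ}.
\begin{enumerate}
\item[(B1)] The group $\Br(Y_{\bar L})[p^\infty]$ contains a subgroup $(\QQ_p/\ZZ_p)^r$ with quotient of finite exponent \cite[Lem.~2.6]{LQ}.
\item[(B2)] The kernel of $\Br(Y)\to\Br(Y_{\bar L})$ is killed by the order of the finite group scheme $\Pic^0_{Y/L}/\Pic^0_{Y/L,\red}$ \cite[Cor.~2.3 and the proof of Lem.~2.2]{LQ}.
\item[(B3)] The map $\Br(Y)\to H^0_{\fppf}(\Spec L,R^2g_*\GG_m)$ is surjective \cite[proof of Prop.~2.1]{LQ}.
\end{enumerate}
Let $\CR_j=R^2f_*\mu_{p^j}$, computed on the big fppf site of $B$. By the generic representability theorem of Bragg--Olsson \cite{BO}, each $\CR_j$ is an affine group scheme of finite type over a dense open subset of $B$. For $b\in B(L)$, the Kummer sequence gives a map
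$$\beta_j:\CR_{j,b}(L)\lra\CR_{j,b}(\bar L)=H^2_{\fppf}(X_{b,\bar L},\mu_{p^j})\lra\Br(X_{b,\bar L})[p^j].$$
The second arrow has the finite kernel $\Pic(X_{b,\bar L})/p^j$. For $m\geq n$, the power map $\mu_{p^m}\to\mu_{p^n}$ induces $r_{m,n}:\CR_m\to\CR_n$, and
\begin{equation}\label{kummer}
\beta_n\circ r_{m,n}=p^{m-n}\beta_m.
\end{equation}

\subsubsection*{Proof of Theorem \ref{brauerthm} (1)}
\begin{proof}
We first choose the constants. The order of the group scheme in (B2) is the geometric multiplicity of the Picard scheme. Since $\Pic^\tau_{\CX/B}$ is of finite type, we may shrink $B$ so that this order is a fixed number $p^c$ for all fibers. Let $I$ be the image of $\Br(X_{K^s})[p^\infty]$ in $\Br(X_{\bar K})$. By (B1) and (B2) there is an $e$ with
$$p^eI\cong(\QQ_p/\ZZ_p)^\delta.$$
Put $n=e+c+1$. Choose $m\geq n$ such that $p^{m-n}$ kills the quotient in (B1) for $X_{\bar K}$. We will show that $N=p^{m-1}$ works.

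By \eqref{kummer}, the image of $\CR_m(\bar K)$ in $\CR_n(\bar K)$ is finite. Shrink $B$ so that $\CR_m$ and $\CR_n$ are representable. The image of $r_{m,n}$ is constructible, so after shrinking again it lies in a closed subscheme $Z\subseteq\CR_n$ which is finite over the base. Proposition \ref{finite} gives a web $(U,\omega)$, a cover $U'\to U$ and sections $s_1,\dots,s_r\in\CR_n(U')$. Let $\Gamma$ be the finite subgroup of $\CR_n(U')$ generated by the $p^es_i$.

Embed the function field of $U'$ in $K^s$. By (B3), the generic values of the $\beta_n(s_i)$ lie in $I$. So $\beta_n$ maps $\Gamma$ to $p^eI$ at the generic point. If $\Gamma_0$ is the kernel of this map, then $\Gamma/\Gamma_0$ is generated by at most $\delta$ elements. Each element of $\Gamma_0$ becomes the class of a line bundle over a finite extension of $K$. This equality spreads out to a finite surjective cover of a dense open subset of $U'$. After shrinking $U$, we may therefore assume that $\beta_n$ kills $\Gamma_0$ at every point. Then for every $b'\in U'(L)$ the group $\beta_n(\Gamma(b'))$ is generated by at most $\delta$ elements.

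Now let $b\in B(k)$ be transverse. Put $L=k^s$ and $A=\Br(X_{b,L})[p^\infty]$, and choose a lift $b'\in U'(L)$. Write $\bar\alpha$ for the image of $\alpha\in A$ in $\Br(X_{b,\bar L})$. Any $\alpha\in A[p^m]$ lifts to $H^2_{\fppf}(X_{b,L},\mu_{p^m})$, and so gives a point $x\in\CR_{m,b}(L)$ with $\beta_m(x)=\bar\alpha$. Then $r_{m,n}(x)$ is an $L$-point of $Z$ above $b$, so it equals $s_i(b')$ for some $i$. By \eqref{kummer},
$$p^{m-1-c}\,\bar\alpha=p^e\cdot p^{m-n}\bar\alpha\in\beta_n(\Gamma(b')).$$
Thus the image of $p^{m-1-c}(A[p^m])$ in $\Br(X_{b,\bar L})$ is generated by at most $\delta$ elements. By (B2), multiplication by $p^c$ factors through this image. It follows that
$$(p^{m-1}A)[p]=p^{m-1}(A[p^m])$$
has dimension at most $\delta$ over $\FF_p$. A $p$-primary torsion group with this property embeds in $(\QQ_p/\ZZ_p)^\delta$.
\end{proof}

\subsubsection*{Proof of Theorem \ref{brauerthm} (2)}
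\begin{proof}
Let $\rho$ be the rank of $\NS(X_{\bar K})$, let $\eta\in B(K^s)$ be the generic point, and let $M=R^2f_{\crys*}\CO_\QQ(1)$. The $F$-isocrystal $M$ is overconvergent (see \cite{Amb} or \cite[App.~B]{LQ}). By \cite{KM} it has the same Frobenius polynomials as $R^2f_*\QQ_\ell(1)$, and these have rational coefficients.

The Frobenius polynomials of $T$ are then also rational, and their roots have absolute value $1$. So $\det T$ has order at most $2$, and the roots are permuted by $\alpha\mapsto\alpha^{-1}$. We may take $E=\QQ$ in (C1), so that $T$ has a single companion $T_\iota$. Its slopes are symmetric about $0$, and it is not generically isoclinic by Lemma \ref{kronecker}. Hence its smallest generic slope is negative.

By (C2), the constituents of $M\otimes\overline{\QQ}_p$ are $T_\iota$ and unit-root objects of total rank $\rho$. Conjugation over $\QQ_p$ preserves slopes, so $T_\iota=P\otimes\overline{\QQ}_p$ for an irreducible constituent $P$ of $M$. Theorem \ref{keythm} gives $H(\eta^*P)=0$. By left exactness,
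\begin{equation}\label{upper}
\dim H(\eta^*M)\leq\rho.
\end{equation}

On the other hand, put $H^2(-,\QQ_p(1))=(\varprojlim_jH^2_{\fppf}(-,\mu_{p^j}))[1/p]$, and let $J$ be the image of
$$H^2(X_{K^s},\QQ_p(1))\lra H^2(X_{\bar K},\QQ_p(1)).$$
A $p$-power of any line bundle on $X_{\bar K}$ descends to $K^s$, so $J$ contains $\NS(X_{\bar K})\otimes\QQ_p$. By the Kummer sequence and (B2), the quotient is $V_p\Br(X_{K^s})$. Hence $\dim J=\rho+\delta$.

The map $\mu_{p^j}\to\CO_j^{\crys}$ of syntomic sheaves (see \cite{Bau} or \cite[\S\,4.2]{LQ}) gives a functorial map from $H^2(-,\QQ_p(1))$ to the part of crystalline cohomology on which Frobenius acts by $p$. Over $\bar K$ this map is injective \cite[II.5.5]{Ill}. Over $K^s$ it produces horizontal classes, that is, elements of $H(\eta^*M)$. So $\dim J\leq\dim H(\eta^*M)$, and \eqref{upper} gives $\delta=0$.
\end{proof}

\subsubsection*{Proof of Corollary \ref{surfaces}}
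\begin{proof}
Let $B\subseteq\mathbb{A}^r$ be the space of smooth forms, where $r=\binom{d+3}{3}$. The geometric monodromy on primitive cohomology is Zariski dense in the orthogonal group \cite[Thm.~11.4.9]{KS}. So the generic fiber has geometric Picard number $1$, it satisfies Conjecture \ref{tate} over every finite extension, and the hypothesis of Theorem \ref{brauerthm} (2) holds. Corollary \ref{NS} and Theorem \ref{brauerthm} give all the claims except the last.

Multiplying $\omega$ by a suitable polynomial, we may assume that $\omega=P(x,dx)$, where $P\in\FF_p[x,x']$ is nonzero and vanishes whenever $x\notin U$. A point $a\in\FF_p(t)^r$ is then transverse as soon as $P(a,da/dt)\neq0$. Put $u_i=t^{ph^{2i}}$ and $v_i=t^{ph^{2i+1}}$, so that $a=u+tv$ and $da/dt=v$. As a polynomial in independent variables $t,u,v$, the expression $P(u+tv,v)$ is nonzero. Once $h$ exceeds its degree, our substitution sends its monomials to distinct powers of $t$. Hence $P(a,da/dt)\neq0$.
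\end{proof}

\begin{thebibliography}{DA2}
\bibitem[Abe]{Abe} T. Abe, \emph{Langlands correspondence for isocrystals and the existence of crystalline companions for curves}, J. Amer. Math. Soc. 31 (2018).
\bibitem[Amb]{Amb} E. Ambrosi, \emph{Specialization of N\'eron--Severi groups in positive characteristic}, arXiv:1810.06481.
\bibitem[Bau]{Bau} W. Bauer, \emph{On the conjecture of Birch and Swinnerton-Dyer for abelian varieties over function fields in characteristic $p>0$}, Invent. Math. 108 (1992).
\bibitem[BO]{BO} D. Bragg and M. Olsson, \emph{Representability of cohomology of finite flat abelian group schemes}, arXiv:2107.11492.
\bibitem[BV]{BV} A. Buium and J. F. Voloch, \emph{Lang's conjecture in characteristic $p$: an explicit bound}, Compositio Math. 103 (1996).
\bibitem[CC]{CC} A. Cadoret and F. Charles, \emph{A remark on uniform boundedness for Brauer groups}, arXiv:1801.07322.
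\bibitem[CT]{CT} A. Cadoret and A. Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations, I}, Duke Math. J. 161 (2012).
\bibitem[Chr]{Chr} A. Christensen, \emph{Specialization of N\'eron--Severi groups in characteristic $p$}, preprint (2018).
\bibitem[DA1]{DA1} M. D'Addezio, \emph{Parabolicity conjecture of $F$-isocrystals}, Ann. of Math. 198 (2023).
\bibitem[DA2]{DA2} M. D'Addezio, \emph{The monodromy groups of lisse sheaves and overconvergent $F$-isocrystals}, Selecta Math. 26 (2020).
\bibitem[dJ]{dJ} A. J. de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES 82 (1995).
\bibitem[De1]{De1} P. Deligne, \emph{La conjecture de Weil, II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[De2]{De2} P. Deligne, \emph{Finitude de l'extension de $\QQ$ engendr\'ee par des traces de Frobenius, en caract\'eristique finie}, Mosc. Math. J. 12 (2012).
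\bibitem[DK]{DK} V. Drinfeld and K. Kedlaya, \emph{Slopes of indecomposable $F$-isocrystals}, Pure Appl. Math. Q. 13 (2017).
\bibitem[Ill]{Ill} L. Illusie, \emph{Complexe de de Rham--Witt et cohomologie cristalline}, Ann. Sci. \'Ec. Norm. Sup. 12 (1979).
\bibitem[KM]{KM} N. Katz and W. Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).
\bibitem[KS]{KS} N. Katz and P. Sarnak, \emph{Random matrices, Frobenius eigenvalues, and monodromy}, AMS Colloq. Publ. 45 (1999).
\bibitem[Ke1]{Ke1} K. Kedlaya, \emph{Notes on isocrystals}, J. Number Theory 237 (2022).
\bibitem[Ke2]{Ke2} K. Kedlaya, \emph{\'Etale and crystalline companions, I and II}, arXiv:1811.00204 and arXiv:2008.13053.
\bibitem[Ke3]{Ke3} K. Kedlaya, \emph{Semistable reduction for overconvergent $F$-isocrystals, I}, Compos. Math. 143 (2007).
\bibitem[Kos]{Kos} T. Koshikawa, \emph{Overconvergent unit-root $F$-isocrystals and isotriviality}, Math. Res. Lett. 24 (2017).
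\bibitem[KP]{KP} R. Krishnamoorthy and A. P\'al, \emph{Rank 2 local systems and abelian varieties}, Selecta Math. 27 (2021).
\bibitem[Laf]{Laf} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
\bibitem[LS]{LS} C. Lazda and A. Skorobogatov, \emph{Boundedness of the $p$-primary torsion of the Brauer groups of K3 surfaces}, arXiv:2407.07989.
\bibitem[LQ]{LQ} Z. Li and Y. Qin, \emph{On $p$-torsions of geometric Brauer groups}, with an appendix by V. Ertl, arXiv:2406.19518.
\bibitem[MP]{MP} D. Maulik and B. Poonen, \emph{N\'eron--Severi groups under specialization}, Duke Math. J. 161 (2012).
\bibitem[Ric]{Ric} R. W. Richardson, \emph{A rigidity theorem for subalgebras of Lie and associative algebras}, Illinois J. Math. 11 (1967).
\bibitem[Ser]{Ser} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, Vieweg (1989).
\bibitem[Vol]{Vol} J. F. Voloch, \emph{Diophantine approximation on abelian varieties in characteristic $p$}, Amer. J. Math. 117 (1995).
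\end{thebibliography}

\end{document}
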